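\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\def\O{\mathcal{O}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Cubic forms over fields of finite transcendence degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a field of finite transcendence degree $d$ over $\Q$. We show that every cubic form over $K$ in at least $s_d$ variables has a non-trivial zero, where $s_0=14$ and $s_d=6^{6d+10}$ for $d\ge1$. This extends the theorem of Bernert and Hochfilzer for imaginary quadratic fields. Exponential growth in $d$ is unavoidable. The method applies to diagonal forms of any degree, and as an application we extend the theorems of Birch and Peck on systems of forms from number fields to fields of finite transcendence degree.
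\end{abstract}

\maketitle

\section{Introduction}

A basic question about a field $K$ is how many variables force a cubic form over $K$ to have a non-trivial zero. Over $\Q$, finite bounds go back to Lewis~\cite{Lewis57} and Birch~\cite{Birch57}. Davenport~\cite{Dav63} reached $16$ variables and Heath-Brown~\cite{HB} reached $14$. Recently Bonolis, Browning, Glas and Wang~\cite{BBGW} obtained the optimal value $10$.

Over a general number field, Pleasants~\cite{Pleasants} proved that $16$ variables are enough, and Browning and Vishe~\cite{BV} need only $10$ for non-singular forms. Bernert and Hochfilzer~\cite{BH} carried Heath-Brown's bound over to imaginary quadratic fields and suggested that it should hold for every number field. We extend their theorem to all fields of finite transcendence degree over $\Q$.

\begin{theorem}\label{thm.main}
Let $K$ be a field of finite transcendence degree $d$ over $\Q$. Put $s_0=14$ and $s_d=6^{6d+10}$ for $d\ge1$. Then every cubic form over $K$ in at least $s_d$ variables has a non-trivial zero over $K$.
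\end{theorem}

The case $d=0$ needs only a modest change to the argument of~\cite{BH}. The substance of the theorem is the case $d\ge1$, where we know of no bound in the literature, even for $K=\Q(t)$. In positive characteristic the analogous statement follows from the method of Tsen and Lang~\cite{Lang}, which equates coefficients and solves a large system over the constant field. In characteristic zero that method would need a bound for systems of $r$ cubic forms which is linear in $r$, whereas the recent bound of Dietmann and Wooley~\cite{DW} is $30r^2$. The linear bound of Rydin Myerson~\cite{RM} for the Hasse principle concerns non-singular systems, and the systems that arise here are very singular.

No bound can be smaller than $3^{d+2}+1$. Indeed, if $K$ is finitely generated then it has a valuation with value group $\Z^{d+1}$ and finite residue field. Let $N$ lift a ternary norm form over the residue field, and let the values of $\varpi_j\in K$ represent $\Z^{d+1}/3\Z^{d+1}$. Then $\sum_j\varpi_jN(\mathbf x_j)$ has only the trivial zero. So Theorem~\ref{thm.main} has the correct exponential type of growth. It is natural to expect that $3^{d+2}+1$ variables always suffice, but we do not prove this.

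For $d\ge 1$ we deduce Theorem~\ref{thm.main} from a result on diagonal forms.

\begin{theorem}\label{thm.diag}
Let $K$ have finite transcendence degree $d$ over $\Q$, and let $k\ge2$. Suppose that $k$ is odd or that $K$ contains a totally imaginary number field. If $a_1,\dots,a_s\in K$ and
\[
s\ge 2^{k-3}(2k)^{3d+5},
\]
then $a_1x_1^k+\dots+a_sx_s^k$ has a non-trivial zero over $K$.
\end{theorem}

This has consequences for systems and for linear spaces. For number fields the next statement is due to Birch~\cite{Birch57} in the first case and to Peck~\cite{Peck} in the second.

\begin{theorem}\label{thm.systems}
Let $K$ have finite transcendence degree $d$ over $\Q$, and let $F_1,\dots,F_r$ be forms over $K$ in $s$ variables. Suppose that their degrees are all odd or that $K$ contains a totally imaginary number field. If $s$ is large enough in terms of $d$, $r$, $m$ and the degrees, then the forms vanish on a common $m$-dimensional subspace of $K^s$.
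\end{theorem}

To prove Theorem~\ref{thm.diag} we let the $x_i$ range over forms of large degree $e$ on a projective model of $K$, and apply the circle method to the resulting system over $\Z$. The number of equations grows with $e$, and the difficulty is to keep $s$ independent of $e$. We find local solutions with a non-archimedean partition of unity (Section~\ref{sec.local}). We control the minor arcs by an essentially sharp upper bound for multilinear equations (Section~\ref{sec.multi}) and a discrete Brascamp--Lieb inequality (Section~\ref{sec.minor}). Number fields are treated separately in Section~\ref{sec.vdc}.

\subsection*{Notation}
We write $\mathrm e(x)=\exp(2\pi i x)$. Implied constants may depend on all the fixed algebraic data and on $\eps>0$, whose value may vary from line to line. A zero of a polynomial map is \emph{non-singular} if the derivative there is surjective. All our bounds increase with $d$ and a form has finitely many coefficients, so we may assume throughout that $K$ is finitely generated.

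\section{Deduction of Theorems \ref{thm.main} and \ref{thm.systems}}

In this section we assume Theorem~\ref{thm.diag}. We begin with Theorem~\ref{thm.main} for $d\ge1$.

Let $K^{\mathrm q}$ be the quadratic closure of $K$. It is classical (compare~\cite{Leep}) that $j$ quadratic forms in more than $j(j+1)/2$ variables have a common non-trivial zero over $K^{\mathrm q}$. Indeed, by induction the first $j-1$ forms have a zero $\mathbf x$. Imposing orthogonality to $\mathbf x$ and passing to a complement of $\mathbf x$ costs at most $j$ dimensions. Hence these forms vanish on a two-dimensional space, and on this space the last form has a zero.

Put $n=6^{3d+5}$. Let $C$ be a cubic form in at least $n^2$ variables, with symmetric trilinear form $T$. Suppose that $C$ is diagonal with respect to independent vectors $\mathbf v_1,\dots,\mathbf v_j$ over $K^{\mathrm q}$, where $j<n$. To add a vector $\mathbf v$ from a complement of their span, we must solve the $j(j+1)/2$ linear equations $T(\mathbf v_a,\mathbf v_b,\mathbf v)=0$ and the $j$ quadratic equations $T(\mathbf v_a,\mathbf v,\mathbf v)=0$. This is possible because $j+j(j+1)<n^2$. So $C$ has a diagonal subform in $n$ variables over a finite tower of quadratic extensions of $K$. By Theorem~\ref{thm.diag} with $k=3$, it has a non-trivial zero over this tower.

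The zero descends through each quadratic step. Suppose that $C(\mathbf u+\sqrt D\,\mathbf v)=0$. If $\mathbf u$ and $\mathbf v$ are dependent, then both are zeros. Otherwise the binary form $C(x\mathbf u+y\mathbf v)$ is divisible by $y^2-Dx^2$, and the remaining linear factor provides a zero. \qed

\medskip

For Theorem~\ref{thm.systems} we use two classical reductions, valid over any field of characteristic zero. If diagonal forms of each degree in sufficiently many variables have non-trivial zeros, then every system of forms in sufficiently many variables vanishes on a subspace of prescribed dimension (Brauer~\cite{Brauer}). The same holds with all degrees restricted to be odd (Birch~\cite{Birch57}; see also~\cite{BDS}). The resulting bounds depend on the field only through the bounds for diagonal forms, so Theorem~\ref{thm.diag} applies. \qed

\section{Algebraic preliminaries}\label{sec.algebra}

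Until the end of Section~\ref{sec.minor} we work under the hypotheses of Theorem~\ref{thm.diag}. We may assume that all $a_i$ are non-zero. Put
\[
\nu=2d+2,\qquad w=2^kk^{\nu},\qquad n_0=2^{k+3d+1}k^{2d+5},
\]
so that $s\ge 2k^dn_0$ and $n_0>2w$.

Suppose that $V\subset\mathbb P^{\nu-1}_{\Q}$ is smooth, integral and projective, with function field $K$, and that $H$ is a divisor in the hyperplane class. We write $R=\bigoplus R_j$ for its homogeneous coordinate ring, with generators $t_1,\dots,t_\nu$. We regard $R_j$ as a subspace of $H^0(V,jH)\subset K$. The two spaces agree for large $j$.

\begin{lemma}\label{lem.model}
One can choose $V$, $H$, an integer $\delta\ge1$ and $g_i\in K^\times$ so that the elements $b_i=a_ig_i^k$ lie in $R_\delta$, and at every point of $V$ at least $n_0$ of the forms $b_i$ are non-zero.
\end{lemma}

\begin{proof}
By Hironaka's theorem~\cite{Hironaka} there is a smooth projective model $V_0$ of $K$ on which the divisors of all $a_i$ are supported on a strict normal crossings divisor $\sum D_j$. Each point lies on at most $d$ of the $D_j$.

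Let $I(\emptyset)=\{1,\dots,s\}$. For each sequence $j_1,\dots,j_l$ of distinct indices, with $l\le d$, we use the pigeonhole principle to choose $\epsilon(j_1,\dots,j_l)\in\{0,\dots,k-1\}$ and a set
\[
I(j_1,\dots,j_l)\subset I(j_1,\dots,j_{l-1})
\]
of at least $sk^{-l}$ indices $i$ with $\operatorname{ord}_{D_{j_l}}(a_i)\equiv\epsilon(j_1,\dots,j_l)\pmod k$. For a set $\sigma$ of $l\le d$ indices, let $U_\sigma=V_0\setminus\bigcup_{j\notin\sigma}D_j$. On $U_\sigma$ define the ideal sheaf
\begin{equation}\label{eq.ideal}
J_\sigma=\sum_{(j_1,\dots,j_l)}\O\Bigl(-\sum_{h=1}^l\bigl(\epsilon(j_1,\dots,j_h)+kh\bigr)D_{j_h}\Bigr),
\end{equation}
where the sum is over the orderings of $\sigma$.

If $\tau\subset\sigma$, then $J_\sigma$ restricts to $J_\tau$ on $U_\tau$. Indeed, the orderings that begin with $\tau$ give the summands of $J_\tau$. Any other ordering of $\sigma$ induces an ordering of $\tau$. In it each $j\in\tau$ either has the same predecessors as before or moves to an earlier position, so its coefficient does not increase. Since $U_\sigma\cap U_{\sigma'}=U_{\sigma\cap\sigma'}$, the $J_\sigma$ glue to an ideal sheaf $J$.

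Choose a smooth projective model $V\to V_0$ on which $J\O_V=\O(-M)$ is invertible. Write
\[
\dv(a_i)-M=\Delta_i+kL_i,
\]
where $\Delta_i$ has coefficients in $\{0,\dots,k-1\}$. At a given point of $V$, the ideal $J\O_V$ is generated by a single summand in~\eqref{eq.ideal}. The point then lies outside $\Delta_i$ for all $i$ in the corresponding set $I(j_1,\dots,j_l)$, and this set has at least $2n_0$ elements.

Choose a divisor $A$ such that $H=kA-M$ is very ample. A general subsystem of $|H|$ embeds $V$ in $\mathbb P^{2d+1}$. Take $c$ large and put $\delta=1+kc$. The systems $|L_i+A+cH|$ have no base points. So we may successively choose members $G_i=\dv(g_i)+L_i+A+cH$ such that no point lies on more than $d$ of them. Then
\[
\dv(b_i)+\delta H=\Delta_i+kG_i,
\]
and the lemma follows since $2n_0-d\ge n_0$.
\end{proof}

We fix these data from now on. The next lemma turns the last assertion of Lemma~\ref{lem.model} into a statement in linear algebra. Its proof uses the functoriality familiar from Harder--Narasimhan filtrations.

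\begin{lemma}\label{lem.subspaces}
Extend scalars to $\overline\Q$. If $j$ is large enough, then every subspace $Z\subset R_j$ satisfies
\[
\sum_{i=1}^s\dim\bigl((b_iR_{j-\delta}+Z)/Z\bigr)\ge 2w\dim(R_j/Z).
\]
\end{lemma}

\begin{proof}
Put $\phi_j(Z)=\sum_i\dim(Z\cap b_iR_{j-\delta})-2w\dim Z$. The assertion is that $R_j$ maximises $\phi_j$. Among the maximisers choose one, $Z_j$, of largest dimension.

Let $t\in R_1$. Put $Z^+=Z_{j+1}+tZ_j$ and $Z^-=\{z\in Z_j:tz\in Z_{j+1}\}$. Multiplication by $t$ identifies $Z_j/Z^-$ with $Z^+/Z_{j+1}$, and it maps multiples of $b_i$ to multiples of $b_i$. Hence
\[
\phi_{j+1}(Z^+)-\phi_{j+1}(Z_{j+1})\ge\phi_j(Z_j)-\phi_j(Z^-)\ge0 .
\]
So $Z^+=Z_{j+1}$, and $\bigoplus Z_j$ is an ideal. Let $\overline R$ be the quotient ring.

Suppose that the Hilbert polynomial of $\overline R$ is non-zero. At each minimal prime of $\overline R$ of largest dimension, at least $n_0$ of the $b_i$ are units. The additivity of multiplicities therefore gives
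\[
\sum_i\dim(b_i\overline R_{j-\delta})\ge(n_0-o(1))\dim\overline R_j\qquad(j\to\infty).
\]
As $n_0>2w$, this means $\phi_j(R_j)>\phi_j(Z_j)$ for large $j$, a contradiction. Thus $Z_j=R_j$ for large $j$.
\end{proof}

The following degeneration uses quadratic weights in the manner of Strassen~\cite{Strassen}.

\begin{lemma}\label{lem.ci}
For every $e\ge1$, the equation
\[
\sum_{\rho=1}^{k^{\nu-1}}x_{\rho,1}\cdots x_{\rho,k}=0\qquad(x_{\rho,a}\in R_e\otimes\C)
\]
defines a variety of codimension $\dim R_{ke}$.
\end{lemma}

\begin{proof}
Fix a monomial order and use the standard monomials $t^\kappa$ as a basis of $R$. Every divisor of a standard monomial is standard. Choose a linear function $\omega$ of the exponents which induces the order in degree $ke$.

Index the summands by the $k^{\nu-1}$ vectors $\rho\in\{0,\dots,k-1\}^\nu$ whose coordinate sum is divisible by $k$. Write each as $\rho=\rho_1+\dots+\rho_k$, where the $\rho_a$ are non-negative integer vectors with equal coordinate sums. Let $x_{\rho,a,\kappa}$ be the coefficient of $t^\kappa$ in $x_{\rho,a}$, and give it the weight
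\[
N\omega(\kappa)+\|\kappa-\rho_a+\rho/k\|_2^2
\]
with $N$ large.

Consider the equation attached to a standard monomial $t^\mu$ of degree $ke$. A term $\prod_ax_{\rho,a,\kappa_a}$ occurs in it with coefficient $1$ if $\sum\kappa_a=\mu$. Otherwise it can occur only if $\omega(\sum\kappa_a)>\omega(\mu)$. In the first case the vectors $\kappa_a-\rho_a+\rho/k$ add up to $\mu$, and the sum of their squared lengths is least exactly when they are equal. So there is a unique term of least weight, given by
\[
\rho\equiv\mu\pmod k,\qquad\kappa_a=\rho_a+(\mu-\rho)/k .
\]
Each variable in this term determines $\mu$. The initial terms of the equations are therefore monomials in disjoint sets of variables, and they define a variety of codimension $\dim R_{ke}$. A homogeneous ideal has the same dimension as its initial ideal, so the lemma follows.
\end{proof}

\section{The circle method}\label{sec.circle}

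For $e\ge1$ consider the map
\[
\Phi\colon R_e^s\to R_{ke+\delta},\qquad\Phi(x)=b_1x_1^k+\dots+b_sx_s^k .
\]
Choose lattices $\Gamma_0\subset R_e$, $\Gamma_1\subset R_{ke}$ and $\Gamma_2\subset R_{ke+\delta}$, with bases, such that $\Gamma_1$ contains all products of $k$ elements of $\Gamma_0$ and $b_i\Gamma_1\subset\Gamma_2$ for all $i$. Then $\Phi$ is a system of $r=\dim R_{ke+\delta}$ integral forms of degree $k$ in $n=s\dim R_e$ variables. Since $s>k^{d+1}$, we have $n>kr$ for large $e$. Let $N(P)$ count the integer zeros of $\Phi$ in $P\mathcal B$, where $\mathcal B=[-\frac12,\frac12]^n$. Theorem~\ref{thm.diag} follows from the next result.

\begin{theorem}\label{thm.asymptotic}
There are arbitrarily large $e$ for which $N(P)\sim\sigma P^{n-kr}$ as $P\to\infty$, with $\sigma>0$.
\end{theorem}

\subsection{The major arcs}
We need the standard treatment of the major arcs twice, so we state it for any system $\Phi$ of $r$ integral forms of degree $k\ge2$ in $n$ variables and any box $\mathcal B$. For $\alpha\in(\R/\Z)^r$ put
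\[
S(\alpha)=P^{-n}\sum_{x\in P\mathcal B\cap\Z^n}\mathrm e(\alpha\cdot\Phi(x)).
\]
Let $\mathfrak M(Q)$ be the set of $\alpha$ with $|\alpha-a/q|\le QP^{-k}$ for some $q\le Q$ and $a\in\Z^r$. Let $\mathfrak m(Q)$ be its complement.

\begin{lemma}\label{lem.major}
Suppose that $\Phi$ has a non-singular zero over every $\Q_p$ and a non-singular real zero in the interior of $\mathcal B$. Put $\Delta=1/(2r+4)$, and suppose that for some $\eta>0$ we have
\begin{equation}\label{eq.minor}
\int_{\mathfrak m(P^\Delta)}|S(\alpha)|\,d\alpha\ll P^{-kr-\eta}.
\end{equation}
Then $N(P)\sim\sigma P^{n-kr}$ with $\sigma>0$.
\end{lemma}

\begin{proof}
Let $Q=P^\Delta$, and put
\[
S_{q,a}=q^{-n}\sum_{x\bmod q}\mathrm e(a\cdot\Phi(x)/q),\qquad I(\gamma)=\int_{\mathcal B}\mathrm e(\gamma\cdot\Phi(x))\,dx .
\]
The arcs of $\mathfrak M(2Q)$ around reduced fractions are disjoint. Splitting into residue classes gives
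\[
S(a/q+\gamma P^{-k})=S_{q,a}I(\gamma)+O(Q^2/P)
\]
on these arcs. Summed over $q,a$ and integrated over $\gamma$, the error is $O(Q^{2r+3}/P)=O(1/Q)$.

By~\eqref{eq.minor}, the total mass of $|S_{q,a}I(\gamma)|$ over the range $Q<\max(q,|\gamma|)\le2Q$ is therefore bounded by a negative power of $Q$. This holds for every large $Q$. Hence $\mathfrak S=\sum_{q,a}S_{q,a}$ and $\mathfrak I=\int I(\gamma)\,d\gamma$ converge absolutely, and $N(P)=(\mathfrak S\mathfrak I+o(1))P^{n-kr}$.

The series $\mathfrak S$ is the absolutely convergent product of the $p$-adic densities, which are positive by Hensel's lemma. By Fourier inversion, the image of Lebesgue measure on $\mathcal B$ under $\Phi$ has a continuous density, with value $\mathfrak I$ at $0$. This value is positive by the implicit function theorem.
\end{proof}

\section{Local solubility}\label{sec.local}

We return to the map $\Phi\colon R_e^s\to R_{ke+\delta}$.

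\begin{theorem}\label{thm.local}
There are arbitrarily large $e$ for which $\Phi$ has a non-singular zero over $\R$ and over every $\Q_p$.
\end{theorem}

Call a valued field $F$ \emph{admissible} if $F=\Q_p$ or $F=\kappa((\pi))$, where $\kappa$ has characteristic zero and, for every $j$, any $j$ forms of degree $k$ over $\kappa$ in more than $kj$ variables have a common non-trivial zero. In this section $F$ is admissible, $\O$ is its valuation ring and $\pi$ is a uniformiser. We write $R_F=R\otimes F$, with graded pieces $R_{F,j}$, and we use the letter $\Phi$ in every degree.

\subsection{Approximate zeros at a point}
Let $X$ be the set of multiplicative ultrametric seminorms $|\cdot|_z$ on $R_F$ which extend the absolute value of $F$ and satisfy $\max_j|t_j|_z=1$. By Tychonoff's theorem, $X$ is compact under pointwise convergence. The forms with $|f|_z=0$ generate a prime ideal $\mathfrak p_z$, which defines a point of $V_F$. By Lemma~\ref{lem.model}, the set $I(z)=\{i:|b_i|_z\ne0\}$ has at least $n_0$ elements.

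\begin{lemma}\label{lem.point}
Let $z\in X$, and let $I\subset I(z)$ have $k^{d+5}$ elements. Then there are an index $i\in I$ and a vector $u$ of forms of equal degree, supported on $I$, such that
\begin{equation}\label{eq.approx}
|\Phi(u)|_z<|k^2b_iu_i^k|_z .
\end{equation}
\end{lemma}

\begin{proof}
Write $v$ for the additive valuation attached to $z$, with $v(\pi)=1$, and put $N=2v(k)+1$.

We first note that $j$ forms $f_1,\dots,f_j$ of degree $k$ over $\O$ in more than $k(k^3-1)j$ variables have a primitive common zero modulo $\pi^N$. For $N=1$ this is Chevalley's theorem or the hypothesis on $\kappa$. Otherwise $F=\Q_p$ with $p\mid k$, so $p^N\le k^3$, and we use a variant of Schanuel's theorem~\cite{Schanuel}. The polynomial $\prod_h\binom{f_h-1}{p^N-1}$ takes a unit value exactly when $p^N$ divides every $f_h$. Its degree is less than the number of variables, so its alternating sum over the vectors with entries in $\{0,1\}$ vanishes. The origin contributes a unit, and hence so does another such vector.

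Now let $\overline R=R_F/\mathfrak p_z$, whose Hilbert polynomial is non-zero of degree at most $d$. Choose $c$ so large that
\begin{equation}\label{eq.hilbert}
k^{d+4}\dim\overline R_c>k(k^3-1)\dim\overline R_{kc+\delta}.
\end{equation}
Since $F$ is complete and discretely valued, $\overline R_c$ has a basis $(y_h)$ with $v(\sum\xi_hy_h)=\min v(\xi_hy_h)$ for all $\xi_h\in F$.

For $\theta\in[0,k)$ consider the pairs $(i,h)$, with $i\in I$, for which some multiple $y_{ih}=\pi^ly_h$ satisfies $\theta\le v(b_iy_{ih}^k)<\theta+1$. Each pair qualifies for a proportion $1/k$ of all $\theta$. So for some $\theta$ there are at least $k^{d+4}\dim\overline R_c$ such pairs. Put $u_i=\sum_h\xi_{ih}y_{ih}$, summed over these pairs.

As a form in $\xi$, the expression $\Phi(u)$ has coefficients in the lattice $\{f\in\overline R_{kc+\delta}:v(f)\ge\theta\}$. By~\eqref{eq.hilbert} there is a primitive $\xi$ with $v(\Phi(u))\ge\theta+N$. If $\xi_{ih}$ is a unit, then $v(b_iu_i^k)<\theta+1$. Lifting $u$ to $R_F$ gives~\eqref{eq.approx}.
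\end{proof}

\subsection{Patching data}
We shall add up approximate zeros after multiplying them by high powers of forms, which serve as cut-off functions. To obtain uniformity in $p$, we record what is needed as a finite list of conditions.

Put $L=(k-1)(d+1)$. Let $\Lambda\subset R_{F,\delta}$ be the $\O$-module generated by the $b_i$ and the monomials of degree $\delta$ in the $t_j$. A \emph{patching datum} consists of positive integers $m,c,l$ and the following objects.
\begin{itemize}
\item Forms $h_1,\dots,h_J$ which span $R_{F,m}$. We write $A=\bigoplus A_j$, where $A_j$ is the $\O$-span of the monomials of degree $j$ in these forms.
\item A family $\mathcal C$ of subsets of $\{1,\dots,J\}$ of size at most $d+1$, closed under taking subsets. We write $\mathcal M$ for the set of formal monomials of degree $L$ in the $h_j$ whose support lies in $\mathcal C$.
\item For each $\mu\in\mathcal M$, a set $I_\mu\subset\{1,\dots,s\}$ and a vector $u_\mu\in A_{cL}^s$ supported on $I_\mu$.
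\end{itemize}
These are subject to four conditions.
\begin{enumerate}
\item[(P1)] If $T\subset\{1,\dots,J\}$ is not in $\mathcal C$, then $\prod_{j\in T}h_j^c\in\pi A$.
\item[(P2)] If $\mu\ne\mu'$ and $I_\mu\cap I_{\mu'}\ne\emptyset$, then the support of $\mu\mu'$ is not in $\mathcal C$.
\item[(P3)] $\Phi(u_\mu)\in\pi^{2l+1}A_{kcL}\Lambda$ for all $\mu$.
\item[(P4)] $\pi^l\mu^{kc}\Lambda\subset\nabla\Phi(u_\mu)\cdot A_{cL}^s+\pi^{l+1}A_{kcL}\Lambda$ for all $\mu$.
\end{enumerate}
Here $\nabla\Phi(u)\cdot y=\sum_ikb_iu_i^{k-1}y_i$. The \emph{shape} of the datum is $(m,c,l,J,\mathcal C,(I_\mu))$.

\begin{lemma}\label{lem.patch}
Suppose that a patching datum exists over $F$. Then $\Phi$ has a non-singular zero over $F$ in degree $e=mLN$ for every $N\ge N_0$, where $N_0$ depends only on the shape.
\end{lemma}

\begin{proof}
The modules $W=A_{LN}^s$ and $Y=A_{kLN}\Lambda$ are lattices in $R_{F,e}^s$ and $R_{F,ke+\delta}$, and $\Phi\colon W\to Y$ has coefficients in $\O$. Put
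\[
x=\sum_{\mu\in\mathcal M}\mu^{N-c}u_\mu\in W.
\]
Each cross term in $\Phi(x)$ contains a factor $(\mu\mu')^{N-c}$ with $\mu,\mu'$ as in (P2), and $(\mu\mu')^c\in\pi A$ by (P1). Together with (P3), this gives $\Phi(x)\in\pi^{2l+1}Y$ for large $N$.

We claim that
\begin{equation}\label{eq.jacobian}
\pi^l\omega\lambda\in\nabla\Phi(x)\cdot W+\pi^{l+1}Y
\end{equation}
for every monomial $\omega=\prod h_j^{e_j}$ of degree $kLN$ and every $\lambda\in\Lambda$. Let $T=\{j:e_j\ge c\}$. If $T\notin\mathcal C$, then $\omega\in\pi A$ and the claim is clear.

Suppose that $T\in\mathcal C$, and put $N_1=(k-1)N+c(l+2)$. Then
\[
\sum_{j\in T}\Bigl\lfloor\frac{e_j}{N_1}\Bigr\rfloor\ge\frac{kLN-cJ}{N_1}-(d+1).
\]
The right side tends to $L$ as $N\to\infty$, so the integer on the left is at least $L$ for large $N$. Thus $\omega=\mu^{N_1}\omega'$ for some $\mu\in\mathcal M$ and some monomial $\omega'$. By (P4) there is $y\in A_{cL}^s$, supported on $I_\mu$, with
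\[
\nabla\Phi(u_\mu)\cdot y\equiv\pi^l\mu^{kc}\lambda\pmod{\pi^{l+1}A_{kcL}\Lambda}.
\]
Put $y'=\mu^{c(l+1)}\omega'y\in W$. Each cross term in $\nabla\Phi(x)\cdot y'$ contains a factor $(\mu\mu')^{c(l+1)}\in\pi^{l+1}A$. Hence
\[
\nabla\Phi(x)\cdot y'\equiv\mu^{(k-1)(N-c)}\nabla\Phi(u_\mu)\cdot y'\equiv\pi^l\omega\lambda\pmod{\pi^{l+1}Y}.
\]
This proves~\eqref{eq.jacobian}. Nakayama's lemma now gives $\pi^lY\subset\nabla\Phi(x)\cdot W$, and Hensel's lemma gives a non-singular zero congruent to $x$ modulo $\pi^{l+1}W$.
\end{proof}

\subsection{A partition of unity}

\begin{lemma}\label{lem.exists}
A patching datum exists over every admissible field.
\end{lemma}

\begin{proof}
Consider a finite family of forms of equal degree with no common zero on $X$. We call a member \emph{dominant} at $z$ if its seminorm at $z$ is maximal in the family.

\emph{Step 1: a finite cover.} For $z\in X$, apply Lemma~\ref{lem.point} to every subset $I\subset I(z)$ of size $k^{d+5}$. Let $U_z$ be the open neighbourhood of $z$ on which all the resulting inequalities~\eqref{eq.approx} hold. Let $D_z$ be the product of the corresponding forms $b_iu_i^k$. Consider the family consisting of
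\[
f_z=\pi D_z^a,\qquad\Bigl(\frac{D_z\Phi(u)}{k^2b_iu_i^k}\Bigr)^a\ \text{ for each }I,\qquad\pi^{a'}t_j^{\deg f_z}\ \text{ for each }j.
\]
If $a$ and then $a'$ are large, $f_z$ is dominant on a neighbourhood of $z$. Moreover $f_z$ is dominant only at points of $U_z$.

Choose finitely many of these neighbourhoods which cover $X$. As in Tate's construction of standard coverings~\cite{Tate}, form all products with one factor from each chosen family, and keep those which have at least one factor $f_z$. At each point the largest of all the products is attained by one that is kept. So a kept product is dominant only where all its factors are.

We obtain forms $g_1,\dots,g_q$ and points $z_1,\dots,z_q$ such that $D_{z_\alpha}$ divides $g_\alpha$, and $g_\alpha$ is dominant only on $U_{z_\alpha}$.

\emph{Step 2: bounding the overlap.} By compactness, the last property persists when each $|g_\alpha|$ is multiplied by a real number $\lambda_\alpha$ close to $1$. Any $d+2$ of the $g_\alpha$ satisfy a non-zero homogeneous relation $\sum c_\kappa g^\kappa=0$. If the corresponding numbers $\lambda_\alpha|g_\alpha|_z$ are equal and non-zero, then two terms of the relation have the same seminorm. That is, $|c_\kappa|\lambda^{-\kappa}=|c_{\kappa'}|\lambda^{-\kappa'}$ for some $\kappa\ne\kappa'$.

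Choose $\lambda_\alpha\in|\pi|^{\Q}$ avoiding these finitely many equations. Replace $g_\alpha$ by $\pi^{a_\alpha}g_\alpha^a$, where $|\pi|^{a_\alpha}=\lambda_\alpha^a$. Now at most $d+1$ forms are dominant at any point. Write $y_\alpha=\log|g_\alpha|_z$. By compactness there is $\eta_0>0$ such that, at every $z$, at most $d+1$ indices satisfy $y_\alpha\ge\max_\beta y_\beta-\eta_0$, and $z\in U_{z_\alpha}$ for each of them.

\emph{Step 3: barycentric subdivision.} Let $b$ be a large multiple of $q!$. For non-empty $\sigma\subset\{1,\dots,q\}$ put
\[
h_\sigma=\pi^{-|\sigma|}\prod_{\alpha\in\sigma}g_\alpha^{b/|\sigma|}.
\]
These forms have a common degree $m$. We have $b^{-1}\log|h_\sigma|_z=\overline y_\sigma+\eta|\sigma|$, where $\overline y_\sigma$ is the mean of the $y_\alpha$ over $\sigma$ and $\eta=-b^{-1}\log|\pi|>0$. We may assume that $\eta q^2\le\eta_0$.

Suppose that $h_\sigma$ is dominant at $z$. Comparison with singletons shows that $y_\alpha\ge\max_\beta y_\beta-\eta q^2$ for all $\alpha\in\sigma$. Hence
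\begin{equation}\label{eq.dominant}
|\sigma|\le d+1\qquad\text{and}\qquad z\in U_{z_\alpha}\ \text{ for all }\alpha\in\sigma .
\end{equation}

Let $y$ be the least $y_\alpha$ with $\alpha\in\sigma$. We claim that $y_\beta<y$ for $\beta\notin\sigma$. Exchanging two indices shows that $y_\beta\le y$. If equality holds, comparison with $\sigma\cup\{\beta\}$ gives $\overline y_\sigma-y\ge\eta(|\sigma|+1)$, and in particular $|\sigma|\ge2$. Removing an index with $y_\alpha=y$ then gives $\overline y_\sigma-y\le\eta(|\sigma|-1)$, a contradiction. It follows that the sets $\sigma$ which are dominant at $z$ form a chain under inclusion.

As $h_1,\dots,h_J$ we take the $h_\sigma$, together with the monomials of degree $m$ in the $t_j$. We multiply these monomials by a power of $\pi$ so large that they are never dominant. Let $\mathcal C$ consist of the sets of forms which are simultaneously dominant at some point. Each is a chain of at most $d+1$ sets $\sigma$.

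\emph{Step 4: allocating the variables.} For $\mu\in\mathcal M$, let $\sigma(\mu)$ be the largest set in its support. Let its \emph{type} $\tau(\mu)\in\Z_{\ge0}^{d+1}$ list the exponents of the sets of size $1,\dots,d+1$. There are $\binom{L+d}{d}\le4^{d+1}k^d$ types.

For each $\sigma$ of size at most $d+1$ fix $\alpha(\sigma)\in\sigma$. In order of increasing $|\sigma|$, choose for each type $\tau$ a set $I_{\sigma,\tau}\subset I(z_{\alpha(\sigma)})$ of size $k^{d+5}$, disjoint from all earlier $I_{\sigma',\tau'}$ with $\sigma'\subset\sigma$. This is possible because
\[
2^{d+1}\cdot4^{d+1}k^d\cdot k^{d+5}\le n_0 .
\]
Put $I_\mu=I_{\sigma(\mu),\tau(\mu)}$. Two distinct monomials supported on a common chain have different types, and their largest sets are comparable. So (P2) holds.

\emph{Step 5: the remaining conditions.} For a non-constant monomial $\omega$ in the $h_j$, let $B_\omega$ be the part of $A[1/\omega]$ of degree zero, and let $\widehat B_\omega$ be its $\pi$-adic completion. Then $B_\omega[1/\pi]$ is the part of $R_F[1/\omega]$ of degree zero. Every bounded multiplicative seminorm on the Banach algebra $\widehat B_\omega[1/\pi]$ comes from a point of $X$. At that point $|h_j|^{\deg\omega}\le|\omega|$ for all $j$, so all the factors of $\omega$ are dominant.

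We use two facts~\cite[Theorems 1.2.1 and 1.3.1]{Berkovich}. A non-zero commutative Banach ring has a bounded multiplicative seminorm. The spectral radius of an element is the maximum of its values under such seminorms.

If $\omega=\prod_{j\in T}h_j$ with $T\notin\mathcal C$, then the Banach algebra is zero. So $1\in\pi B_\omega$, and (P1) holds for all large $c$.

Now let $\mu\in\mathcal M$ and $\alpha=\alpha(\sigma(\mu))$. Let $u$ and $i$ be the vector and index attached to $z_\alpha$ and $I_\mu$ in Step 1. The form $b_iu_i^k$ divides $g_\alpha$, and hence divides $\mu$ in $R_F$. By~\eqref{eq.approx} and~\eqref{eq.dominant}, the element $\xi=-\Phi(u)/(b_iu_i^k)$ of $\widehat B_\mu[1/\pi]$ has spectral radius less than $|k|^2$. Since $k^{2j}\binom{1/k}{j}\in\Z$, the binomial series for $(1+\xi)^{1/k}$ converges to a unit. Put $\hat y_i=(1+\xi)^{1/k}$ and $\hat y_j=u_j/u_i$ for $j\ne i$. Then
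\[
\sum_{j\in I_\mu}(b_j/b_i)\hat y_j^k=0 .
\]
After scaling by a power of $\pi$, we may assume that all $\hat y_j$ lie in $\widehat B_\mu$.

Choose $l$ so that $\pi^l\Lambda/b_i\subset k\hat y_i^{k-1}\widehat B_\mu$ for every $\mu$. A sufficiently close approximation $y\in B_\mu^s$ to $\hat y$, supported on $I_\mu$, satisfies
\[
\sum_j(b_j/b_i)y_j^k\in\pi^{2l+1}B_\mu,\qquad\pi^l\Lambda/b_i\subset ky_i^{k-1}B_\mu+\pi^{l+1}B_\mu .
\]
Multiply these relations by $b_i\mu^{kc}$ and put $u_\mu=\mu^cy$. For large $c$ the denominators disappear and the relations hold in $R_F$. They are then (P3) and (P4).
\end{proof}

\subsection{Proof of Theorem~\ref{thm.local}}
We first show that finitely many shapes suffice for all the fields $\Q_p$. There are countably many shapes, and the existence of a datum of a given shape is a first-order statement about the valued field. If the claim failed, there would be primes $p_j$ such that $\Q_{p_j}$ has no datum of any of the first $j$ shapes. By Lemma~\ref{lem.exists} we have $p_j\to\infty$.

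By the Ax--Kochen theorem~\cite{AK}, a non-principal ultraproduct of the $\Q_{p_j}$ is elementarily equivalent to $\kappa((\pi))$, where $\kappa$ is the ultraproduct of the fields $\mathbb F_{p_j}$. The field $\kappa((\pi))$ is admissible by Chevalley's theorem, so it has a datum. The shape of this datum then occurs for infinitely many $j$, a contradiction. By Lemma~\ref{lem.patch}, every large and sufficiently divisible $e$ therefore works for all $p$ at once.

If $k$ is odd, then $\R((\pi))$ is admissible by the Borsuk--Ulam theorem. So $\Phi$ has a non-singular zero over $\R((\pi))$ for large and sufficiently divisible $e$. This field embeds in a real closed field, and Tarski's principle gives a non-singular real zero.

Suppose instead that $K$ contains a totally imaginary number field $K_0$. For large $e$ the spaces $R_e$ and $R_{ke+\delta}$ are $K_0$-vector spaces, and $\Phi$ is a polynomial map over $K_0$. Its variety of non-singular zeros is non-empty, since it has a point over $K_0\otimes\Q_2$. It therefore has a point over $K_0\otimes\R$, which is a product of copies of $\C$. \qed

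\section{Auxiliary multilinear equations}\label{sec.multi}

Weyl differencing leads to a multilinear system. We count its solutions by shrinking one block of variables at a time.

\begin{lemma}\label{lem.multi}
Let $T\colon\Z^{n_1}\times\dots\times\Z^{n_k}\to\Z^r$ be a multilinear map whose complex zero locus has codimension $r$. Put $n=2k(n_1+\dots+n_k)$. Then the equation
\[
T(x^{(1)})+\dots+T(x^{(2k)})=0
\]
has $O(P^{n-kr+\eps})$ integer solutions of size at most $P$.
\end{lemma}

\begin{proof}
Write the equation as $T'(x)+T'(x')=0$, where $T'$ is a sum of $k$ copies of $T$, defined on $W_1\times\dots\times W_k$. Let $D_i(x)$ be the codimension of the image of the linear map $W_i\to\C^r$ obtained by fixing the other arguments of $T'$.

For a single copy of $T$, the locus where this codimension is at least $D$ has codimension at least $D$, since otherwise the zero locus of $T$ would be too large. If $D_i(x)\ge D$, then each of the $k$ copies lies in that locus. Hence
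\begin{equation}\label{eq.corank}
\operatorname{codim}\{x:D_i(x)\ge D\}\ge kD .
\end{equation}

Let $\Omega$ be any irreducible subvariety of the solution set. Let $f_i$ be the dimension of a general fibre of the projection of $\Omega$ which forgets $(x_i,x_i')$. We claim that
\begin{equation}\label{eq.fibres}
f_1+\dots+f_k\le n-kr .
\end{equation}
Let $(x,x')$ be a general point of $\Omega$, and let $\mathcal N$ be the space of covectors vanishing on the tangent space there. Let $\mathcal N_i$ be the space of their restrictions to $W_i\oplus W_i$. Then $f_i\le2\dim W_i-\dim\mathcal N_i$.

Let $D$ be the largest of the numbers $D_i(x)$ and $D_i(x')$. By symmetry we may suppose that it is attained at $x$. By~\eqref{eq.corank}, the space $\mathcal N$ contains a subspace $\mathcal N'$ of dimension at least $kD$ which involves only the unprimed coordinates. It also contains the differentials of the $r$ equations. So the restriction of $\mathcal N_i$ to the primed copy of $W_i$ has rank at least $r-D$, and its kernel contains the restriction $\mathcal N_i'$ of $\mathcal N'$. Therefore
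\[
\sum_i\dim\mathcal N_i\ge k(r-D)+\sum_i\dim\mathcal N_i'\ge kr,
\]
which proves~\eqref{eq.fibres}.

By Noetherian induction, the solution set is a finite union of dense open subsets of such varieties $\Omega$, on each of which all fibres of the $i$-th projection lie in varieties of dimension $f_i$ and bounded degree.

For positive reals $P_1,\dots,P_k$, let $N(P_1,\dots,P_k)$ count the integer solutions with $|x_i|,|x_i'|\le P_i$. One of the finitely many pieces contains a positive proportion of them. Let $B\ge1$, and fix all the variables except $(x_i,x_i')$. The real points of the corresponding fibre of this piece, within the box, can be covered by $O(B^{f_i})$ cubes of side $P_i/B$. This is the standard covering bound for real algebraic sets of bounded degree~\cite[Chapter 5]{YC}. The equation is linear in $(x_i,x_i')$, so two solutions in one cube differ by a solution of size at most $P_i/B$. Thus
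\[
N(P_1,\dots,P_k)\ll B^{f_i}N(P_1,\dots,P_i/B,\dots,P_k)\qquad(1\le i\le k).
\]

For $\mathbf j\in\Z^k$ put $u(\mathbf j)=\log N(B^{j_1},\dots,B^{j_k})$. Multiplying the $k$ inequalities and using~\eqref{eq.fibres}, we obtain
\[
u(\mathbf j)\le\frac{(n-kr)\log B+c}{k}+\frac1k\sum_{i=1}^ku(\mathbf j-\mathbf e_i),
\]
where the $\mathbf e_i$ are the unit vectors and $c$ is independent of $B$ and $\mathbf j$.

Iterate this $kJ$ times, starting from $(J,\dots,J)$. The final term is the mean of $u$ at the end of a random walk, where each coordinate has mean $0$ and variance at most $J$. Since $u(\mathbf j)\ll1+|\mathbf j|\log B$, we find that
\[
\log N(B^J,\dots,B^J)\le J(n-kr)\log B+cJ+O(1+\sqrt J\log B).
\]
The lemma follows on fixing $B$ with $c\le\eps\log B$ and letting $J\to\infty$.
\end{proof}

\section{Weyl differencing and the minor arcs}\label{sec.minor}

We use the notation of Section~\ref{sec.circle}, with a large $e$ supplied by Theorem~\ref{thm.local}. Put $n_1=\dim R_e$ and $r_1=\dim R_{ke}$. For $\beta\in\operatorname{Hom}(\Gamma_1,\R/\Z)$ let
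\[
f(\beta)=P^{-n_1}\sum_{x\in\Gamma_0,\ |x|\le P/2}\mathrm e(\beta(x^k)).
\]
For a homomorphism $\alpha$ on $\Gamma_2$ write $(\pi_i\alpha)(y)=\alpha(b_iy)$. Then $S(\alpha)=\prod_if(\pi_i\alpha)$.

\begin{lemma}\label{lem.mean}
We have $\int|f(\beta)|^w\,d\beta\ll P^{-kr_1+\eps}$.
\end{lemma}

\begin{proof}
Weyl differencing~\cite[\S2]{Birch62} shows that $|f(\beta)|^{2^{k-1}}$ is $O(P^{\eps-(k-1)n_1})$ times the number of $x_1,\dots,x_{k-1}\in\Gamma_0$ of size at most $P$ such that
\[
\|k!\,\beta(x_1\cdots x_{k-1}y)\|<P^{-1}
\]
for each basis vector $y$ of $\Gamma_0$. The Fej\'er kernel of order $\lfloor P/4\rfloor$ is non-negative, and it is $\gg P$ within $1/P$ of an integer. Hence
\[
|f(\beta)|^{2^{k-1}}\ll P^{\eps-kn_1}\sum_{|x_1|,\dots,|x_k|\le P}\omega(x_k)\,\mathrm e\bigl(k!\,\beta(x_1\cdots x_k)\bigr)
\]
with weights $0\le\omega\le1$. Raise this to the power $2k^\nu$ and integrate. We are left to count the solutions of an equation formed from $2k$ copies of the map in Lemma~\ref{lem.ci}. Lemma~\ref{lem.multi} gives the required bound.
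\end{proof}

To combine the $s$ factors of $S(\alpha)$ we need a discrete Brascamp--Lieb inequality. It is due to Bennett, Carbery, Christ and Tao~\cite{BCCT} and, in this form, to Christ, Demmel, Knight, Scanlon and Yelick~\cite{CDKSY}. We recall the proof.

\begin{lemma}\label{lem.BL}
Let $\pi_i\colon W\to W_i$ be linear maps of finite-dimensional spaces over a finite field. Let $\theta_i\ge0$ satisfy $\dim U\le\sum_i\theta_i\dim\pi_iU$ for every subspace $U\subset W$. Then for all non-negative functions $\psi_i$ on $W_i$ we have
\[
\sum_{x\in W}\prod_i\psi_i(\pi_ix)^{\theta_i}\le\prod_i\Bigl(\sum_{y\in W_i}\psi_i(y)\Bigr)^{\theta_i}.
\]
\end{lemma}

\begin{proof}
We argue by induction on $\dim W$ and then on the number of factors. Normalise each $\psi_i$ to have sum $1$, and discard the factors with $\theta_i=0$ or $\pi_i=0$. Decreasing the $\theta_i$ cannot decrease the left side. So we may assume that equality holds in the hypothesis for some $U\ne0$.

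If $U\ne W$, the hypothesis holds both for $U$ and for the maps $W/U\to W_i/\pi_iU$. We apply the inequality on each coset of $U$, and then on $W/U$.

Suppose that equality holds only for $0$ and $W$. If there is one factor, then $\pi_1$ is injective and $\theta_1=1$, so we are done. Otherwise move $\theta$ in both directions along a line on which $\sum\theta_i\dim\pi_iW$ is constant, until some $\theta_i$ vanishes or equality holds for another subspace. The inequality is known at both endpoints, and H\"older's inequality gives it in between.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.asymptotic}}
By duality, Lemma~\ref{lem.subspaces} says that $\dim U\le\frac1{2w}\sum_i\dim\pi_iU$ for every subspace $U$ of $\operatorname{Hom}(\Gamma_2,\overline\Q)$. This is a first-order statement. It therefore holds over $\overline{\mathbb F}_q$, and hence over $\mathbb F_q$, for all large primes $q$.

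Since $w$ is even, $|f|^w$ is a trigonometric polynomial with frequencies $O(P^k)$. Choose a prime $q\asymp P^k$ larger than all of them. By Lemma~\ref{lem.mean}, uniformly in $\beta$,
\[
\sum_{a\in\mathbb F_q^{r_1}}|f(\beta+a/q)|^w=q^{r_1}\int|f|^w\ll P^\eps .
\]
Lemma~\ref{lem.BL} with $\theta_i=1/(2w)$ now gives $\sum_{a\in\mathbb F_q^r}|S(\alpha+a/q)|^{1/2}\ll P^\eps$ for every $\alpha$. Integrating, we obtain
\begin{equation}\label{eq.half}
\int|S(\alpha)|^{1/2}\,d\alpha\ll P^{-kr+\eps}.
\end{equation}

By Theorem~\ref{thm.local}, the Jacobian of $\Phi$ has full rank outside a proper subvariety. Birch's form of Weyl's inequality~\cite[Lemmas 3.3 and 4.3]{Birch62} therefore gives $S(\alpha)\ll P^{-\eta}$ on $\mathfrak m(P^\Delta)$, for some $\eta>0$. Together with~\eqref{eq.half}, this proves~\eqref{eq.minor}. The real zero may be scaled into the interior of $\mathcal B$, and Lemma~\ref{lem.major} completes the proof. \qed

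\section{Van der Corput on average over number fields}\label{sec.vdc}

It remains to prove Theorem~\ref{thm.main} for $d=0$. We follow the method of Heath-Brown~\cite{HB} as adapted in~\cite{BH}. The restriction to imaginary quadratic fields in~\cite{BH} comes from comparing the height of a number with its norm. We avoid it by recording the error of approximation at each embedding separately and then arguing with norms. The notation of this section is independent of Sections~\ref{sec.algebra} and~\ref{sec.local}--\ref{sec.minor}.

Let $K$ have degree $n$, ring of integers $\O$ and different $\mathfrak d$. For $\xi\in K_\R=K\otimes\R$ put $|\xi|=\max_\sigma|\sigma\xi|$, where $\sigma$ runs over the $n$ complex embeddings. Suppose that $C$ is a cubic form over $\O$ in $s=14$ variables with no non-trivial zero, and let $M(\mathbf h)$ be its Hessian matrix. Then Davenport's geometric condition holds (\cite[Lemma 3.5]{Pleasants}, \cite[Lemma 4.1]{BH}):
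\begin{equation}\label{eq.geometric}
\#\{\mathbf h\in\O^s:|\mathbf h|\le H,\ \operatorname{rank}M(\mathbf h)=\rho\}\ll H^{n\rho}\qquad(H\ge1).
\end{equation}

The form $C$ has a non-trivial zero over every completion of $K$~\cite{Lewis52}. It is non-degenerate, so it also has a non-singular one. After a change of variables over $K$, there is a zero in $K_\R^s$ at which $\partial C/\partial x_1$ is invertible. Let $\mathcal B$ be a small box centred at this zero, and put
\[
S(\alpha)=P^{-ns}\sum_{\mathbf x\in P\mathcal B\cap\O^s}\mathrm e(\operatorname{tr}\alpha C(\mathbf x))\qquad(\alpha\in K_\R/\mathfrak d^{-1}).
\]
We regard $C$ as a system of $n$ integral forms. By Lemma~\ref{lem.major}, we reach a contradiction once we prove~\eqref{eq.minor} with $r=n$ and $k=3$.

\subsection{The dissection}
Given $\alpha$, choose a non-zero pair $(q,a)\in\O\times\mathfrak d^{-1}$ which minimises $\max(|q|,P^{12/5}|\beta|)$, where $\beta=q\alpha-a$. By Minkowski's theorem the minimum is $O(P^{6/5})$, so $q\ne0$. The ideal $\mathfrak g=q\O+a\mathfrak d$ has bounded norm, since otherwise we could multiply the pair by a small element of $\mathfrak g^{-1}$. Thus $\mathfrak g$ contains a fixed positive integer $g$.

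After multiplying the pair by a unit, there are powers of two $R\ge1$ and $B_\sigma$ such that
\[
|\sigma q|\asymp R,\qquad|\sigma\beta|+RP^{-3}\asymp B_\sigma\qquad\text{for all }\sigma .
\]
There are $O(P^\eps)$ choices of these parameters. Fix one, and let $\mathcal A$ be the corresponding part of the minor arcs. For $1\le H\le P$ put
\[
E(H)=\prod_\sigma(R+HP^2B_\sigma)^{1/n},\qquad X=E(P).
\]
Then
\begin{equation}\label{eq.sizes}
R\le E(H)\le X\le E(H)P/H,\qquad E(P^{2/5})\ll P^{6/5}.
\end{equation}
There are $O(R^n)$ choices for $q$, and $O(R^n)$ for $a$ modulo $q\mathfrak d^{-1}$. Hence
\[
\operatorname{meas}\mathcal A\ll(RX/P^3)^n .
\]
The coordinates of $a/q$ have a common denominator $O(X^n)$, and $|\beta/q|\ll X^nP^{-3}$. So $X\gg P^{\Delta/n}$ unless $\mathcal A$ is empty.

\begin{lemma}\label{lem.dio}
Let $b\in\O$ and $u\in\mathfrak d^{-1}$ satisfy $|b|\ll\lambda HP^2$ and $|\alpha b-u|\ll\lambda$. If $\lambda E(H)$ is sufficiently small, then $q\mid gb$. If $\lambda HP^2/E(H)$ is also sufficiently small, then $b=0$.
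\end{lemma}

\begin{proof}
The element $ab-qu=q(\alpha b-u)-\beta b$ of $\mathfrak d^{-1}$ has norm $O((\lambda E(H))^n)$, so it vanishes. Hence $b\mathfrak g\subset q\O$ and $|\beta b|\ll R\lambda$. For each $\sigma$ it follows that
\[
|\sigma(b/q)|\ll\frac{\lambda HP^2}{R+HP^2B_\sigma}.
\]
Under the second hypothesis, the algebraic integer $gb/q$ therefore has norm less than $1$ in absolute value.
\end{proof}

\subsection{Differencing}
Put
\[
T_{\mathbf h}(\alpha)=P^{-ns}\sum_{\mathbf x,\,\mathbf x+\mathbf h\in P\mathcal B}\mathrm e\bigl(\operatorname{tr}\alpha(C(\mathbf x+\mathbf h)-C(\mathbf x))\bigr),
\]
and write $\|\cdot\|$ for the distance to $(\mathfrak d^{-1})^s$. Weyl differencing and Davenport's shrinking lemma~\cite[Lemma 12.6]{DavBook} apply over any number field exactly as in~\cite[\S\S6--8]{BH}. For $0<Y\le P$ they give
\begin{align}
|S(\alpha)|^4&\ll P^\eps Y^{-2ns}\#\{(\mathbf h,\mathbf w):|\mathbf h|,|\mathbf w|\ll Y,\ \|\alpha M(\mathbf h)\mathbf w\|\ll Y^2/P^3\},\label{eq.W}\\
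|T_{\mathbf h}(\alpha)|^2&\ll P^\eps Y^{-ns}\#\{\mathbf w:|\mathbf w|\ll Y,\ \|\alpha M(\mathbf h)\mathbf w\|\ll Y/P^2\}.\label{eq.T}
\end{align}

In~\eqref{eq.W} take $Y^2$ to be a small multiple of $\min(X,P^3/X)$. Lemma~\ref{lem.dio} with $H=P$ forces $M(\mathbf h)\mathbf w=0$. By~\eqref{eq.geometric} we get $|S(\alpha)|^4\ll P^\eps Y^{-ns}$, a bound which is trivial if $Y<1$. Thus
\begin{equation}\label{eq.weyl}
\int_{\mathcal A}|S|\ll P^{-3n+\eps}\bigl(RX^{-3/4}+RX^{11/4}P^{-21/4}\bigr)^n .
\end{equation}

For the second bound, let $H$ be the largest number in $[1,P^{2/5}]$ with $H^{20}\le E(H)^6R$. Put $E=E(H)$ and $t=HP^2$. Van der Corput's inequality in the variables $x_2,\dots,x_s$ gives
\[
|S(\alpha)|^2\ll(PH^{s-1})^{-n}\sum_{\mathbf h}\omega(\mathbf h)T_{\mathbf h}(\alpha),
\]
with weights $0\le\omega\le1$ supported on $|h_2|,\dots,|h_s|\ll H$.

Let $\psi\ge0$ be a Schwartz function on $K_\R$ which is at least $1$ on the unit ball and has compactly supported Fourier transform. Integrate the last inequality against $\psi(t(\alpha-\alpha_0))$. Only the terms with $|C(\mathbf x+\mathbf h)-C(\mathbf x)|\ll HP^2$ survive. By the choice of $\mathcal B$, these have $|h_1|\ll H$.

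For each $(q,a)$, the corresponding part of $\mathcal A$ is covered by $O((E/R)^n)$ balls of radius $1/t$ centred at its own points. Let $\Theta_q(\mathbf h)$ be the supremum of $|T_{\mathbf h}(\alpha)|$ over all $\alpha$ within $P^\eps/t$ of a point of $\mathcal A$ belonging to $q$. Then
\begin{equation}\label{eq.second}
\int_{\mathcal A}|S|^2\ll\Bigl(\frac{RE}{P^3H^{14}}\Bigr)^n(1+\Sigma),\qquad\Sigma=R^{-n}\sum_q\sum_{|\mathbf h|\ll H}\Theta_q(\mathbf h).
\end{equation}

\begin{lemma}\label{lem.Sigma}
We have $\Sigma\ll P^\eps$.
\end{lemma}

\begin{proof}
Moving $\alpha$ by at most $P^\eps/t$ changes $E$ by a factor $P^{O(\eps)}$. We allow for this by reducing the values of $Y$ below by such a factor. Let $M(\mathbf h)$ have rank $\rho$, and note that $H^2\ll P^2/E$ by~\eqref{eq.sizes}.

With $Y=\min(H^2,E/H)$ in~\eqref{eq.T}, Lemma~\ref{lem.dio} forces $M(\mathbf h)\mathbf w=0$. With $Y=H^2$ it forces $q\mid gM(\mathbf h)\mathbf w$. In the latter case let $D$ be a non-zero $\rho\times\rho$ minor of $M(\mathbf h)$, and let $G^n$ be the norm of the ideal $(q,gD)$. Once the other $s-\rho$ coordinates of $\mathbf w$ are fixed, each of the remaining $\rho$ is determined modulo an ideal of norm $\asymp(R/G)^n$. The two cases together give
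\[
\Theta_q(\mathbf h)\ll P^\eps\bigl(H^{-2}+\min(H/E,G/R)\bigr)^{n\rho/2}.
\]
By~\eqref{eq.geometric}, the term $H^{-2}$ contributes $O(P^\eps)$ to $\Sigma$. So does the minimum if $H^3\le E$.

Suppose that $H^3>E$. Then $H^{20}\le E^6R$ implies $H^2\le R$. The divisor bound gives $R^{-n}\sum_qG^n\ll P^\eps$. The contribution of the minimum is therefore $O(P^\eps)$ for $\rho=0$, and $O(P^\eps(H^2/R)^{n/2})$ for $\rho=1$. For $2\le\rho\le14$ it is
\[
\ll P^\eps\Bigl(\frac{H^2}R\Bigl(\frac{H^3}E\Bigr)^{\rho/2-1}\Bigr)^n\le P^\eps\Bigl(\frac{H^{20}}{E^6R}\Bigr)^n\le P^\eps .\qedhere
\]
\end{proof}

By~\eqref{eq.second}, Lemma~\ref{lem.Sigma} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq.vdc}
\int_{\mathcal A}|S|\ll P^{-3n+\eps}\,\Xi^{n/2},\qquad\Xi=R^2XEH^{-14}.
\end{equation}

\subsection{The minor arcs}
If $H=P^{2/5}$, then~\eqref{eq.sizes} gives $\Xi\le E^4PH^{-15}\ll P^{-1/5}$. Otherwise $H^{20}=E^6R$, so that
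\[
\Xi=R^{13/10}XE^{-16/5},\qquad X\le PE^{7/10}R^{-1/20}.
\]
We use $R\le E$ in each of the three remaining cases.
\begin{enumerate}
\item If $E\ge P^{5/6}$, then $\Xi\le PE^{-5/4}\le P^{-1/24}$.
\item If $X\le R^{3/2}$, then $\Xi\le XR^{-19/10}\le X^{-4/15}$.
\item If neither holds, then $RX^{-3/4}\le X^{-1/12}$ and
\[
RX^{11/4}P^{-21/4}\le E^{223/80}P^{-5/2}\le P^{-17/96}.
\]
\end{enumerate}
Since $X\gg P^{\Delta/n}$, one of~\eqref{eq.weyl} and~\eqref{eq.vdc} always saves a fixed power of $P$. This proves~\eqref{eq.minor} and completes the proof of Theorem~\ref{thm.main}. \qed

\end{document}
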